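\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\Ta}{\mathrm{Ta}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GQ}{\mathrm{Gal}(\bar\Q/\Q)}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\tr}{tr}

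\begin{document}

\title{Tate Classes on Orthogonal Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compactified orthogonal Shimura variety of dimension $n$, the Tate classes of codimension $r<n/2$ are spanned at every level by special cycles and boundary cycles if and only if $3r\le n+1$. In particular, the Tate conjecture holds in all degrees when $n=5$. Beyond the bound, we obtain non-special Tate classes from the vanishing of central $L$-values.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

For a smooth variety $Y$ over $\Q$, let $\Ta^j(Y)$ be the space of classes in $\HH^{2j}(Y_{\bar\Q},\Q_\ell(j))$ that are fixed by an open subgroup of $\GQ$. When $Y$ is projective, Tate conjectured that algebraic cycles span this space. For Shimura varieties, Ramakrishnan \cite{Ram} asked whether Shimura subvarieties already suffice, at least for the classes defined over abelian extensions of the reflex field.

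They do suffice for Hilbert modular surfaces, by Harder, Langlands and Rapoport \cite{HLR}. For Siegel $3$-folds, Qiu \cite{Qiu}, building on work of Weissauer, showed that special cycles and boundary cycles span all Tate classes; see also He and Hoffman \cite{HH}. These are the cases $n=2,3$ of the Shimura varieties attached to quadratic forms of signature $(n,2)$. For general $n$, Bergeron, Millson and M\oe glin \cite{BMM}, joined by Li in the non-compact case \cite{BLMM}, proved that special cycles span the classes of type $(r,r)$ when $3r<n+1$. We determine the exact range for Tate classes.

Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, with $n\geq3$. We assume that it has Witt index $2$, which is automatic for $n\ge5$. Put $G=\SO(V)$. For a neat compact open subgroup $K\subset G(\A_f)$, let $X=X_K$ be the Shimura variety of level $K$, and let $\tX$ be a smooth projective toroidal compactification over $\Q$. \emph{Special cycles} are the subvarieties attached to positive definite subspaces of $V$ (Sect.~\ref{cycles}). \emph{Boundary cycles} are the cycles supported on $\tX\setminus X$.

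\begin{theorem}\label{main}
Let $0\le r<n/2$.
\begin{itemize}
\item[(1)] Suppose $3r\le n+1$. For every $K$, every $\ell$ and $j\in\{r,n-r\}$, the space $\Ta^j(\tX)$ is spanned by closures of special cycles and boundary cycles.
\item[(2)] Suppose $3r>n+1$. For every sufficiently small $K$ there is a Hodge class in $\HH^{2r}(\tX,\Q(r))$ with the following properties. It is fixed by $\GQ$ for every $\ell$. It is not a linear combination of boundary cycles and closures of Shimura subvarieties of any type.
\end{itemize}
\end{theorem}

\begin{corollary}
For $n=5$, the Tate conjecture holds for $\tX$ in every codimension. For $n=7$ and all $n\ge9$, Ramakrishnan's question has a negative answer for every $V$.
\end{corollary}

\begin{remark}
We do not know whether the classes in (2) are algebraic. We do not treat the middle degree, and we assert optimality only in codimension $<n/2$. Like \cite{BLMM}, we use $\SO(V)$ rather than $\mathrm{GSpin}(V)$, so for $n=3$ our levels are those coming from $\mathrm{PGSp}_4$.
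\end{remark}

Theorem \ref{main} follows from two statements about Hecke eigenspaces. Fix $r$ with $1\le r<n/2$ and put
\[
a=n+1-2r,\qquad s_0=\frac{a+1}{2}.
\]
Note that $3r\le n+1$ means $r\le a$. In the limit over $K$, let $\PH^{2r}$ be the primitive intersection cohomology of degree $2r$, and let $\SC^r$ be the span of the special cycles of codimension $r$. The Hecke eigenspaces $\PH^{2r}[\psi]$ are indexed by Arthur parameters $\psi=\boxplus_i\,\tau_i\boxtimes R_{b_i}$ (Sect.~\ref{arthur}).

\begin{theorem}\label{criterion}
\begin{itemize}
\item[(1)] If $\PH^{2r}[\psi]$ contains a nonzero Tate class, then $\psi=(\tau_0\boxtimes R_a)\boxplus\psi'$, where $\tau_0$ has odd degree and its Galois representation contains a character of finite order.
\item[(2)] Let $\psi=(\chi\boxtimes R_a)\boxplus\psi'$ with $\chi$ a character. Suppose that $L^S(s_0,\psi'\otimes\chi)\ne0$ for all large finite sets $S$ of places. Then $\PH^{r,r}[\psi]$ lies in $\SC^r$ and is the space of all Tate classes in $\PH^{2r}[\psi]$.
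\end{itemize}
\end{theorem}

\begin{theorem}\label{exotic}
If $r>a$, there is a parameter $\psi$ such that $\PH^{2r}[\psi]\not\subset\SC^r$, while $\GQ$ acts trivially on $\PH^{2r}[\psi](r)$ for every $\ell$ and every isomorphism $\C\cong\bar\Q_\ell$.
\end{theorem}

\begin{remark}
Theorem \ref{criterion} holds for all $r<n/2$. The Galois representation of $\tau_0$ is irreducible for a set of $\ell$ of positive density \cite{PT}, and for such $\ell$ part (1) forces $\tau_0$ to be a character. In that case a vanishing $L$-value is the only possible obstruction.
\end{remark}

The proof has three steps.
\begin{itemize}
\item[Step 1.] Zhu's trace formula \cite{Zhu} shows that $\PH^{2r}[\psi]$ is built from the Galois representations of those $\tau_i$ with $b_i=a$. When $r=a$, a cusp form on $\GL_3$ can contribute classes of type $(r,r)$, and its Galois representation shows that it contributes no Tate class.
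\item[Step 2.] We identify the special part of $\PH^{2r}$ with the part that comes from theta lifts of cusp forms of genus $r$. When the $L$-value is nonzero, we obtain all the relevant representations, cuspidal or residual, from the residue of a Siegel Eisenstein series.
\item[Step 3.] When $r>a$, there is room in $\psi'$ for a block $\tau\boxtimes R_b$ with $b>a$, and $L(s_0,\psi')$ then has the factor $L(\frac12,\tau)$. We take $\tau$ with root number $-1$. The trace formula produces Tate classes, while the theta lifts vanish.
\end{itemize}

The route from Arthur parameters through poles of $L$-functions to Kudla--Millson lifts is that of \cite{BMM,BLMM}. For $3r<n+1$, Theorem \ref{main}(1) follows from their results and our Lemma \ref{boundary}. The new cases are $3r=n+1$ and all of part (2). They expected their bound to be sharp for the whole space of $(r,r)$-forms, which can be larger than the space of Tate classes. Our treatment of $\GL_3$ is modelled on \cite{HLR}, and the pullback formula of Step 2 comes from \cite{Mo,GJS}. That central values obstruct theta lifts goes back to Waldspurger and Rallis. The preprint \cite{Mos} announces a non-special Hodge class in the middle degree for $n=26$, which is outside our range.

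As in \cite{BMM,BLMM}, we use Arthur's classification \cite{Ar}. The results assumed in that book are the subject of work of M\oe glin and Waldspurger and of the preprints \cite{AGIKMS,HD}.

\section{Notations}

Fix an isomorphism $\C\cong\bar\Q_\ell$. Cohomology has complex coefficients unless others are shown. Write $[H]=H(\Q)\backslash H(\A)$, and let $\mathcal A^2(H)$ be the space of square-integrable automorphic forms. Induction and exponents are normalized. The letter $S$ denotes a finite set of places outside which all data are unramified.

\subsection{The group $\OO(V)$}
For $k=0,1,2$, let $V_k$ be the orthogonal complement of $k$ hyperbolic planes in $V$. Thus $V_2$ is positive definite. Let $P_k$ be the parabolic subgroup with Levi factor $\GL_k\times\OO(V_k)$, and let $B=P_1\cap P_2$. Put
\[
s_k=\frac{a+1}{2}-k=\frac{\dim V_k}{2}-r,\qquad t_k=\frac{a-k}{2},\qquad
I_k(s,\sigma)=\mathrm{Ind}_{P_k}^{\OO(V)}\big(|\det|^s\otimes\sigma\big).
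\]
Let $\nu$ be the spinor norm. A \emph{sign character} is an automorphic character of an orthogonal group that is trivial on the special orthogonal group. The trivial representation of $G(\R)$ has infinitesimal character $\varrho=(\frac n2,\frac n2-1,\dots)$, ending with $\frac12$ or $0$. Its first $r$ entries are $\frac n2,\dots,s_0$.

\subsection{Cohomology}
Let $D$ be the space of oriented negative planes in $V_\R$, so that $X(\C)=G(\Q)\backslash D\times G(\A_f)/K$. Put $K_\infty=\SO(n)\times\SO(2)$. Let $\IH^i$ be the limit over $K$ of the intersection cohomology of the Baily--Borel compactification. By the theorems of Looijenga, Saper--Stern and Borel--Casselman,
\[
\IH^i=\HH^i\big(\mathfrak g,K_\infty;\mathcal A^2(G)\big).
\]
The Baily--Borel boundary has codimension $n-1$. So for $i<n$, restriction identifies $(\IH^i)^K$ with the image of $\HH^i(\tX)$ in $\HH^i(X)$, and it respects Hodge types \cite[\S5]{HZ}. The class $\lambda$ of the Hodge bundle gives a decomposition $\IH^{2r}=\PH^{2r}\oplus\lambda\,\IH^{2r-2}$, which is stable under the Hecke and Galois actions.

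The functorial $\ell$-adic de Rham comparison \cite{Be} has the following consequence for a piece $W$ of $\HH^{2j}$ cut out by algebraic maps and Hecke eigenvalues:
\begin{equation}\label{HT}
\dim\{\text{Tate classes in }W\}\ \le\ \text{multiplicity of the Hodge--Tate weight $0$ in }W(j)\ =\ \dim W^{j,j}.
\end{equation}

\subsection{Special cycles}\label{cycles}
Let $U\subset V$ be positive definite of dimension $j$. A special cycle of codimension $j$ is the image in $X$ of a $G(\A_f)$-translate of a connected component of the Shimura variety of $\SO(U^\perp)$. Their classes span $\SC^j\subset\varinjlim\HH^{2j}(X_K)$. Pushing forward shows that $(\SC^j)^K$ is spanned by the special cycles of level $K$.

Write $\Mp_{2j}$ for the metaplectic group if $n$ is odd, and for $\Sp_{2j}$ if $n$ is even. To $\phi\in\mathcal S(V(\A_f)^j)$, Kudla and Millson \cite{KM,Ku} attach a theta series $\theta_{KM}(g,\phi)$ on $\Mp_{2j}(\A)$ with values in closed $(j,j)$-forms. Its class is the holomorphic modular form
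\begin{equation}\label{KM}
\sum_{\beta\ge0}Z(\beta,\phi)\,(-\lambda)^{j-\mathrm{rank}\,\beta}\,q^\beta
\end{equation}
of weight $\frac n2+1$. Here $Z(\beta,\phi)\in\SC^{\mathrm{rank}\,\beta}$ is the cycle of the tuples with Gram matrix $\beta$, weighted by $\phi$.

\begin{lemma}\label{ring}
We have $\lambda\in\SC^1$ and $\SC^1\cdot\SC^j\subset\SC^{j+1}$.
\end{lemma}
\begin{proof}
Modulo special divisors, the series \eqref{KM} of genus one is a constant modular form of positive weight, so it is zero. Thus $\lambda$ is special, both on $X$ and on the Shimura variety $Y$ of any $\SO(U^\perp)$. A special divisor pulls back to a combination of special divisors of $Y$ and of $\lambda$; the latter comes from the branches containing $Y$. Now apply the projection formula.
\end{proof}

\subsection{Cohomological representations}\label{coho}
By Vogan and Zuckerman \cite{VZ}, only one irreducible unitary $(\mathfrak g,K_\infty)$-module has primitive cohomology of type $(r,r)$. It is the module $A_r$ attached to the Levi subgroup $\mathrm U(1)^r\times\SO(n-2r,2)$. We use three facts from \cite[Thms.~5.3, 5.5, 6.16]{VZ}.
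\begin{itemize}
\item[(i)] Its lowest $K_\infty$-type $\delta$ has highest weight $2(e_1+\dots+e_r)$ and multiplicity one. The space $\mathrm{Hom}_{K_\infty}(\wedge^{2r}\mathfrak p,A_r)$ is a line, whose nonzero elements have image $\delta$.
\item[(ii)] The other highest weights are obtained by adding roots $e_i\pm e_0$ with $1\le i\le r$. Here $e_0$ is the basic character of $\SO(2)$.
\item[(iii)] Its Langlands exponent is $(s_1,\max(s_2,0))$.
\end{itemize}
The module $A_r$ extends to $\OO(n,2)$. An irreducible $\pi\subset\mathcal A^2(\OO(V))$ is \emph{of type $r$} if $\pi_\infty$ is one of these extensions. Restriction of forms to $G(\A)$ then maps $\mathrm{Hom}_{K_\infty}(\wedge^{2r}\mathfrak p,\pi)$ onto a subspace $\PH(\pi)\subset\PH^{r,r}$. These subspaces span $\PH^{r,r}$.

\subsection{Arthur parameters}\label{arthur}
Every irreducible $\pi\subset\mathcal A^2(\OO(V))$ has a parameter $\psi=\boxplus_i\,\tau_i\boxtimes R_{b_i}$; see \cite{Ar}, \cite[\S3]{BLMM} and \cite{Sh}. Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{d_i}(\A)$, $R_b$ is the irreducible representation of $\SL_2$ of dimension $b$, and $\sum d_ib_i=2\lfloor n/2\rfloor+2$. Almost all Satake parameters of $\pi$ are those of the isobaric sum of the $\tau_i|\det|^u$, where $u=\frac{b_i-1}{2},\frac{b_i-3}{2},\dots,\frac{1-b_i}2$. The same holds for $\OO(V_k)$. By Jacquet and Shalika \cite{JS}, almost all Satake parameters of an isobaric sum determine its constituents.

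Call the entries of the infinitesimal character of $\tau_i$ its \emph{weights}. If $\psi$ occurs in $\IH^*$, then
\begin{equation}\label{inf}
\text{the numbers $w+u$, with $w$ a weight of $\tau_i$ and $u$ as above, form the multiset $\pm\varrho$.}
\end{equation}
Only $0$ can be repeated in this multiset. So the weights of $\tau_i$ are distinct when $b_i\ge2$. If $\psi=(\chi\boxtimes R_a)\boxplus\psi'$ with $\chi$ a character, then $\psi'$ contributes $\pm s_0,\dots,\pm\frac n2$, together with one $0$ if $n$ is even. In that case every $\tau_i$ has distinct weights. Moreover, $\psi'$ has at most one block with $d_i=1$, and such a block has $b_i=1$.

A $\tau_i$ with distinct weights is tempered at the unramified primes. If the weights of a twist $\tau$ of $\tau_i$ are distinct integers, there is a semisimple Galois representation $\rho(\tau)$ whose Frobenius eigenvalues are the Satake parameters of $\tau$. With a suitable sign convention, its Hodge--Tate weights are the weights of $\tau$. For both facts see \cite[Thm.~2.1.1]{BLGGT}. For degree $3$, $\rho(\tau)$ is irreducible for every $\ell$ \cite{BR}.

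\subsection{Theta correspondence}
For a cuspidal representation $\Sigma$ of $\Mp_{2r}(\A)$, let $\Theta_{V_k}(\Sigma)$ be its theta lift to $\OO(V_k)$. We need the following facts.
\begin{itemize}
\item[(T1)] Let representations of $\OO(W)(\R)$ and $\Mp_{2j}(\R)$ correspond, and put $d=\dim W$. If $d\ge2j$, the infinitesimal character of the first is that of the second followed by the nonnegative terms of $\frac d2-j-1,\frac d2-j-2,\dots$. If $d=2j-1$, that of the second is that of the first followed by $\frac12$ \cite{Pr}.
\item[(T2)] The first nonzero lift of a cuspidal representation in a Witt tower is cuspidal. The constant term of $\Theta_V(\Sigma)$ along $P_k$ lies in $I_k(-t_k,\Theta_{V_k}(\Sigma))$, and it is nonzero when $\Theta_{V_k}(\Sigma)$ is nonzero \cite{Ral}.
\item[(T3)] A nonzero square-integrable lift of an irreducible cuspidal representation is irreducible, by Howe duality \cite{Ho,GT}.
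\item[(T4)] In the Fock model for $\OO(n,2)\times\Mp_{2j}(\R)$, an $\OO(n)\times\OO(2)$-type is given by two Young diagrams with at most $j$ rows each. Its degree is the total number of boxes. Suppose that the type has minimal degree in an irreducible quotient. Then the two diagrams have at most $j$ rows together, and the quotient map is nonzero on the polynomials of that type and degree \cite[\S\S3--4]{Ho}.
\end{itemize}

Let $\pi$ be of type $r$. A \emph{support} of $\pi$ is a pair $(k,\sigma)$, with $t_k>0$ and $\sigma$ an irreducible cuspidal representation of $\OO(V_k)(\A)$, such that $\pi$ embeds in $I_k(-t_k,\sigma)$. For $k=0$ we take this to mean $\sigma=\pi$.

\begin{lemma}\label{support}
Let $(k,\sigma)$ be a support of $\pi$, and let $\varepsilon$ be a sign character.
\begin{itemize}
\item[(i)] The lift of $\sigma\otimes\varepsilon$ to $\Mp_{2j}$ vanishes for $j<r$. Its lift to $\Mp_{2r}$ consists of cusp forms with infinitesimal character $(\frac n2,\dots,s_0)$.
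\item[(ii)] Either $\sigma_\infty$ is tempered, or its Langlands exponents are less than $s_k$.
\end{itemize}
\end{lemma}
\begin{proof}
The infinitesimal character of $\sigma$ is $\varrho$ with $s_1,\dots,s_k$ deleted. If $k\ge1$, a nonzero lift with $j<r$ would make $s_k$ an entry, by (T1). If $k=0$, it would contradict (T4), because the diagram above $\delta$ has at least $r$ rows. The rest of (i) follows from (T1) and (T2).

Part (ii) is Sect.~\ref{coho}(iii) for $k=0$, and it is trivial for $k=2$. For $k=1$, consider a non-tempered unitary representation of $\OO(n-1,1)$ with regular integral infinitesimal character and Langlands exponent $e$. All nonnegative terms of $e,e-1,\dots$ are entries of its infinitesimal character \cite[VI.4]{BW}. Since $s_1$ is missing, $e<s_1$.
\end{proof}

\section{Cycle maps and proof of Theorem \ref{main}}

Let $N^j$ be the kernel of $\HH^{2j}(\tX)\to\HH^{2j}(X)$.

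\begin{lemma}\label{boundary}
For every $j$, the Tate classes in $N^j$ are spanned by boundary cycles.
\end{lemma}
\begin{proof}
By \eqref{HT}, it is enough to show that boundary cycles span the $(j,j)$-part of $N^j$. Now $N^j$ is the image of the lowest weight part of the homology of $\tX\setminus X$. The lowest weight part of Borel--Moore homology is right exact for the decomposition into a closed subset and its complement, and cycles extend by closure. So it suffices to prove, for each boundary stratum $Z$ and each $i$, that algebraic classes span the $(i,i)$-part of $W_{2i}\HH^{2i}(Z)$.

Since $K$ is neat, a stratum over a zero-dimensional cusp is a torus, and only $i=0$ contributes. Any other stratum is a smooth projective family $Z\to Y$ over an open modular curve. Its fibres are abelian varieties, with first cohomology $\mathcal H\otimes V_2$, where $\mathcal H$ is the standard local system of rank two. The Leray spectral sequence has two contributions. The first is the parabolic part of $\HH^1(Y,\wedge^{2i-1}(\mathcal H\otimes V_2))$, which has no $(i,i)$-part by Eichler--Shimura. The second is $\wedge^{2i}(\mathcal H\otimes V_2)^{\SL_2}$. By the first fundamental theorem of invariant theory, it is spanned by products of invariants of degree two. These are spanned by rational $(1,1)$-classes, which come from divisors on $Z$ by the theorem of the fixed part and the Lefschetz $(1,1)$ theorem.
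\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorems \ref{criterion} and \ref{exotic}]
(1) Let $1\le r\le a$, and suppose that $\PH^{2r}[\psi]$ contains a nonzero Tate class. Write $\psi=(\tau_0\boxtimes R_a)\boxplus\psi'$ as in Theorem \ref{criterion}(1). Since $d_0a\le a+2r+1\le3a+1$, we have $d_0\in\{1,3\}$. Irreducibility excludes $d_0=3$. So $\tau_0=\chi$ is a character, and $\psi'$ has degree at most $2r+1$.

A block of $\psi'$ with $b_i\ge2$ has $d_i\ge2$. Hence every block of $\psi'$ has $b_i\le r\le a$. It follows that $L^S(s_0,\psi'\otimes\chi)$ is a product of values $L^S(t,\tau_i\otimes\chi)$ with $t\ge s_0-\frac{a-1}2=1$. These are nonzero \cite{JS0}. By Theorem \ref{criterion}(2), the Tate classes in $\PH^{2r}$ are special. The same applies to all smaller $r$, the case $r=0$ being trivial. By Lemma \ref{ring}, all Tate classes in $\IH^{2r}$ are special.

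Thus a class in $\Ta^r(\tX)$ has special restriction to $X$. Let $L$ be an ample class on $\tX$ defined over $\Q$. Its restriction lies in $\SC^1$, by the case $r=1$. Hard Lefschetz gives $\Ta^{n-r}(\tX)=L^{n-2r}\,\Ta^r(\tX)$, so these classes too have special restriction, by Lemma \ref{ring}. In both degrees, subtract closures of special cycles and apply Lemma \ref{boundary}.

(2) Take $\psi$ as in Theorem \ref{exotic}, and $K$ so small that $\PH^{2r}[\psi]^K\not\subset\SC^r$. The sum of the $\mathrm{Aut}(\C)$-conjugates of this eigenspace is the complexification of a rational Hodge substructure $W$. The group $\GQ$ acts trivially on $W\otimes\Q_\ell(r)$ for every $\ell$. By \eqref{HT}, $W$ has type $(r,r)$. Choose $\alpha\in W\setminus\SC^r$.

The polarization of $\HH^{2r}(\tX,\Q(r))$ defined by $L$ is Galois invariant. So the orthogonal complement of $N^r$ maps isomorphically onto $(\IH^{2r})^K$, respecting Hodge structures and Galois actions. Lift $\alpha$ to this complement.

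It remains to see that every Shimura subvariety of codimension $r<n/2$ is a special cycle. Let $U\subset V$ be the space of Hodge classes at a generic point of such a subvariety. By Zarhin \cite{Za}, the generic Hodge group is the special orthogonal or unitary group of $U^\perp$ over its endomorphism field. If this field is $\Q$, the subvariety is a special cycle. Otherwise its dimension is at most $\frac{n+2}2-1=\frac n2$.
\end{proof}

\section{The decomposition of $\PH^{2r}$}

Let $f$ belong to the Hecke algebra of level $K$. Zhu \cite[Thm.~1]{Zhu} proved Kottwitz's formula \cite{Ko} for $X$. For almost all $p$ and all large $j$, it reads
\begin{equation}\label{zhu}
\sum_i(-1)^i\tr(f\times\Fr_p^j\mid\IH^i)=\sum_H\iota(G,H)\,S^H_{\mathrm{disc}}\big(f^H_\infty\,f^{H,p}\,f^H_{p,j}\big).
\end{equation}
We have used Peng's theorem \cite{Pe} to pass to the spectral side, as in \cite[\S9]{Zhu}. The sum is over the elliptic endoscopic groups $H=H^+\times H^-$, and $f^H=f^{H,p}f^H_p$ is a transfer of $f$. The function $f^H_\infty$ is independent of $f$, $p$ and $j$. For the quasi-split inner form $H=G^*$, it is a nonzero multiple of an Euler--Poincar\'e function. The function $f^H_{p,j}$ is spherical, with Satake transform
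\[
(c^+,c^-)\longmapsto p^{jn/2}\big(\tr\,(c^+)^j-\tr\,(c^-)^j\big).
\]

By \cite[\S\S3.3--3.4]{Ar}, $S^H_{\mathrm{disc}}$ is a sum of pieces indexed by pairs of parameters $(\psi^+,\psi^-)$. For the $i$-th block of $\psi$, put
\begin{equation}\label{mu}
m_i(f)=\sum_H\iota(G,H)\sum_{\psi^+\boxplus\psi^-=\psi}\pm\,S^H_{\mathrm{disc},(\psi^+,\psi^-)}(f_\infty^Hf^H),
\end{equation}
where the sign records whether that block lies in $\psi^+$ or in $\psi^-$.

\begin{proposition}\label{galois}
For all $\gamma\in\GQ$,
\[
\tr\big(f\times\gamma\mid\PH^{2r}[\psi](r)\big)=\sum_{i:\ b_i=a}m_i(f)\tr\rho(\tau_i)(\gamma).
\]
\end{proposition}
\begin{proof}
For a given $f$, only finitely many parameters occur in \eqref{zhu}. Multiply $f$ by an unramified Hecke operator, invariant under the outer automorphism, that takes the value $1$ at $\psi$ and $0$ at the other parameters. By the fundamental lemma, \eqref{zhu} becomes
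\[
\sum_i(-1)^i\tr(f\times\Fr_p^j\mid\IH^i[\psi])=\sum_i m_i(f)\sum_{\alpha,u}\big(\alpha\,p^{n/2+u}\big)^j .
\]
Here $\alpha$ runs over the Satake parameters of $\tau_{i,p}$, and $u$ is as in Sect.~\ref{arthur}.

Both sides are finite sums of exponentials in $j$, so we may compare the terms of a given absolute value. On the left, $\IH^i$ is pure of weight $i$. On the right, a block with $b_i=1$ gives only absolute values greater than $p^{(n-1)/2}\ge p^r$, because $|\alpha|>p^{-1/2}$ \cite{JS}. For the other blocks $|\alpha|=1$. Such a block contributes to the absolute value $p^r$ exactly when $b_i\in\{a,a+2,\dots\}$, and to $p^{r-1}$ exactly when $b_i\in\{a+2,a+4,\dots\}$.

Subtracting the trace on $\IH^{2r-2}[\psi](r-1)$ from that on $\IH^{2r}[\psi](r)$ gives the formula for all powers of almost all $\Fr_p$. Chebotarev's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}(1)]
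By Proposition \ref{galois}, every Galois constituent of $\PH^{2r}[\psi]^K(r)$ occurs in some $\rho(\tau_i)$ with $b_i=a$. The Tate classes form a subrepresentation with finite image, so all its Hodge--Tate weights are $0$. The weights of $\tau_i$ are distinct and symmetric about $0$. Hence a constituent with finite image is a character, and $d_i$ is odd.
\end{proof}

\section{The Kudla--Millson pairing}

Let $\Sigma$ be an irreducible cuspidal representation of $\Mp_{2r}(\A)$ with infinitesimal character $(\frac n2,\dots,s_0)$. Then $\Theta_V(\Sigma)$ is square-integrable, by (T2) and Langlands' criterion. Indeed $t_1>0$, and $t_2>0$ unless $a=2$; in that case $\Theta_{V_2}(\Sigma)=0$ by (T1). Let
\[
\Theta\subset\mathcal A^2(\OO(V))
\]
be the sum of all these lifts and of their twists by sign characters and by the characters $\chi\circ\nu$ with $\chi^2=1$.

\begin{proposition}\label{special}
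$\PH^{2r}\cap\SC^r$ is the sum of the spaces $\PH(\pi)$ over the $\pi\subset\Theta$ of type $r$.
\end{proposition}
\begin{proof}
Sign characters are trivial on $G(\A)$, and $\chi\circ\nu$ is a locally constant function on the Shimura variety. So twisting preserves $\SC^r$ and $\PH^{2r}$.

Let $\pi=\Theta_V(\Sigma)$ be of type $r$. By Sect.~\ref{coho}(ii), the $\OO(n)\times\OO(2)$-type of $\pi_\infty$ above $\delta$ has degree $2r$ or $2r+2$, and all other types have degree at least $2r+2$. So it has minimal degree. By (T4), $\OO(2)$ acts trivially on it, and the lifting is nonzero on the polynomials of type $\delta$ and degree $2r$. These form a single copy of $\delta$ in $\C[M_{n\times r}]$, generated by the square of an $r\times r$ minor in isotropic coordinates.

In the Fock model, the Kudla--Millson form is a nonzero multiple of $\sum_{I,J}\Delta_I\Delta_J\,\omega_{I,1}\wedge\omega_{J,2}$. Here the $\Delta_I$ are the $r\times r$ minors, and the $\omega_{I,1}\wedge\omega_{J,2}$ are distinct basis vectors of $\wedge^{2r}\mathfrak p^*$. So its image contains that copy of $\delta$. Therefore the forms
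\begin{equation}\label{lift}
\int_{[\Sp_{2r}]}\theta_{KM}(g,\phi)\overline{f(g)}\,dg,\qquad f\in\Sigma,
\end{equation}
are not all zero. Since $\pi$ is irreducible, they span $\mathrm{Hom}_{K_\infty}(\wedge^{2r}\mathfrak p,\pi)$. Their classes lie in $\SC^r$ by \eqref{KM} and Lemma \ref{ring}.

For the converse, we first show that $\SC^r$ is spanned by the classes $(\chi\circ\nu)Z(\beta,\phi)$ with $\beta>0$ of size $r$. Let $x$ be a basis of $U$ with Gram matrix $\beta$, and let $\chi\circ\nu$ be trivial on the stabilizer of $x$ in $K$. Choose $\phi$ whose restriction to the tuples with Gram matrix $\beta$ is supported on $Kx$, with $\phi(\kappa^{-1}x)=\chi(\nu(\kappa))$. Then $(\chi\circ\nu)Z(\beta,\phi)$ is the sum of the components of the Shimura variety of $\SO(U^\perp)$, weighted by $\chi\circ\nu$. These characters separate the components, by strong approximation for $\mathrm{Spin}(U^\perp)$. Translating by $G(\A_f)$ proves the claim.

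Now project \eqref{KM} to $\PH^{2r}$. For every $\phi$, the singular coefficients are multiples of $\lambda$ and disappear, so we obtain a holomorphic cusp form. Its coefficients are therefore projections of classes \eqref{lift}, with $f$ a holomorphic cusp form of weight $\frac n2+1$. Such an $f$ has infinitesimal character $(\frac n2,\dots,s_0)$, so these forms take values in $\Theta$. Only the constituents of type $r$ contribute to $\PH^{r,r}$.
\end{proof}

\begin{proposition}\label{theta}
Let $\pi$ be of type $r$, with parameter $\psi=R_a\boxplus\psi'$. If $L^S(s_0,\psi')\ne0$ for all large $S$, then $\pi$ is not orthogonal to $\Theta$.
\end{proposition}

We prove this in the next two sections.

\begin{proof}[Proof of Theorem \ref{criterion}(2)]
After twisting by $\chi\circ\nu$, we may assume $\chi=1$. By Proposition \ref{theta}, the orthogonal complement of $\Theta$ contains no representation of type $r$ with parameter $\psi$. So all such representations lie in $\Theta$, and $\PH^{r,r}[\psi]\subset\SC^r$ by Proposition \ref{special}. By \eqref{HT}, there are no further Tate classes.
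\end{proof}

\section{Nonvanishing theta lifts I}

Let $\pi$ be as in Proposition \ref{theta}, and suppose that it has a support $(k,\sigma)$. Then
\begin{equation}\label{Lsigma}
L^S(s,\sigma)=L^S(s,\psi)\prod_{i=1}^k\zeta^S(s+s_i)^{-1}\zeta^S(s-s_i)^{-1}.
\end{equation}
The value $L^S(s_0,\psi')$ is finite by Sect.~\ref{arthur}, and nonzero by hypothesis. The function $L^S(s,R_a)=\zeta^S(s+s_1)\cdots\zeta^S(s-s_1)$ has a simple pole at $s_0$. So at $s_0$ the function $L^S(s,\sigma)$ has a simple pole if $k=0$, and is finite and nonzero if $k\ge1$.

The space $\mathbb V=V\oplus(-V_k)$ is split. A maximal isotropic subspace is spanned by the diagonal of $V_k$ and the isotropic subspace defining $P_k$. Let $\Phi_s$ be a standard section of the representation of $\OO(\mathbb V)(\A)$ induced from the character $|\det|^s$ of its stabilizer. Let $\mathcal E(\cdot,\Phi_s)$ be the Siegel Eisenstein series.

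We use the regularized Siegel--Weil formula \cite{KR,Mo,JiS} in the following form. At the point $t_k=\frac12(\frac12\dim\mathbb V-1)-r>0$, the series $\mathcal E$ has at most a simple pole. Its residue is a finite sum of functions
\begin{equation}\label{SW}
h\longmapsto\varepsilon(h)\int_{[\Sp_{2r}]}\theta(g,h;\phi)\,dg,
\end{equation}
where $\varepsilon$ is a sign character and the theta kernel is rapidly decreasing in $g$.

For $f\in\sigma$ and $\mathrm{Re}\,s$ large, put
\[
F_s(h)=\int_{\OO(V_k)(\A)}\Phi_s(h,h')f(h')\,dh'\ \in\ I_k(s,\sigma).
\]
The pullback formula \cite[\S2]{Mo}, \cite[\S3]{GJS} is
\begin{equation}\label{pullback}
\int_{[\OO(V_k)]}\mathcal E\big((h,h'),\Phi_s\big)f(h')\,dh'=\sum_{\gamma\in P_k(\Q)\backslash\OO(V)(\Q)}F_s(\gamma h)=:E(h,F_s).
\end{equation}
To recall why, the orbits of $\OO(V)\times\OO(V_k)$ on maximal isotropic subspaces are classified by the dimension of the intersection with $-V_k$. The open orbit has stabilizer $P_k$, and the other orbits contribute zero because $f$ is cuspidal. Outside $S$, the integral defining $F_s$ is the unramified doubling integral of $\sigma$ at $s+\frac k2$. It contributes the scalar
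\begin{equation}\label{unram}
L^S\big(s+\tfrac{k+1}2,\sigma\big)\big/d^S(s),
\end{equation}
where $d^S(s)$ is a product of zeta functions that is finite and nonzero for $s>0$. Observe that $t_k+\frac{k+1}{2}=s_0$.

\begin{lemma}\label{residue}
$E(\cdot,F_s)$ has at most a simple pole at $t_k$, and its residue $\mathcal R$ lies in $\Theta$.
\end{lemma}
\begin{proof}
Insert \eqref{SW} in \eqref{pullback}. The integrals over $g$ and $h'$ may be interchanged, by the rapid decay of the kernel in $g$ and of $f$ in $h'$. Write $\phi$ as a finite sum of tensors for $V$ and $-V_k$. The integral over $h'$ is then a theta lift of $f\varepsilon$. By Lemma \ref{support}, it is a cusp form with infinitesimal character $(\frac n2,\dots,s_0)$. The integral over $g$ lifts this cusp form to $\OO(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{theta} for cuspidal $\pi$]
Take $k=0$, so that $E(\cdot,F_s)=F_s\in\pi$. The local doubling integrals at $S$ can be chosen not to vanish at $t_0$ \cite{KR,Ya}, and \eqref{unram} has a pole there. So $\mathcal R$ is a nonzero element of $\pi\cap\Theta$.
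\end{proof}

\section{Nonvanishing theta lifts II}

Now let $\pi$ be non-cuspidal and of type $r$, with parameter $\psi=R_a\boxplus\psi'$.

\subsection{Constant terms}

\begin{lemma}\label{prime}
There are infinitely many primes $p$ with the following property. The space $V$ is split at $p$, and $\pi_p$ is a subquotient of the representation induced from $\xi_1\otimes\dots\otimes\xi_r\otimes1_{\OO(W)}$, where $\dim W=a+1$ and no $\xi_i^{\pm1}$ belongs to $\{|\cdot|^{s_1},|\cdot|^{s_1-1},\dots,|\cdot|^{-s_1}\}$.
\end{lemma}
\begin{proof}
By Sect.~\ref{arthur}, there is a Galois representation $\rho'$ whose Frobenius eigenvalues are $p^{n/2}$ times the Satake parameters of $\psi'$. Its Hodge--Tate weights are the distinct integers $\frac n2+w$, with $s_0\le|w|\le\frac n2$ or, for even $n$, $w=0$. Let $\omega$ be the character with $\omega(\Fr_p)=p$. Let $\eta_V$ be the discriminant character of $V$ if $n$ is even, and the trivial character otherwise.

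Consider the identity component of the Zariski closure of the image of $\rho'\oplus\omega\oplus\eta_V$. On it, impose the condition that no eigenvalue of $\rho'$ equals $\omega^{n/2+e}$ for $e=s_1,\dots,-s_1$, except for one eigenvalue $\omega^{n/2}$ when $n$ is even. This condition is open. By Sen \cite{Sen}, the group contains the Hodge--Tate cocharacter, and the condition holds at a generic point of that cocharacter. By Chebotarev, it holds at infinitely many $\Fr_p$. Finally, the trivial representation of the split group $\OO(W)$ has parameter $R_a$ for odd $n$, and $R_a\oplus1$ for even $n$.
\end{proof}

\begin{lemma}\label{constant}
There is $k\in\{1,2\}$ with $t_k>0$ such that the constant terms of $\pi$ along $P_k$ are not all zero and lie in $I_k(-t_k,\mathcal C)$, where $\mathcal C$ is the space of cusp forms on $\OO(V_k)$.
\end{lemma}
\begin{proof}
The cuspidal support of $\pi$ lies on the Levi factor of $P_1$, $P_2$ or $B$. By Jacquet--Shalika, its general linear components, together with their duals, form part of the isobaric sum defined by $\psi$.

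Suppose it lies on that of $P_2$. Then $\pi_\infty$ embeds in a representation induced from $\tau_{i,\infty}|\det|^{-e}\otimes\sigma_\infty$, where $d_i=2$, and $e>0$ by square-integrability. The weights of $\tau_i$ are distinct, so $\tau_{i,\infty}$ is a discrete series. The group $\OO(V_2)(\R)$ is compact. Hence $\pi_\infty$ has Langlands exponent $(e,e)$, contrary to Sect.~\ref{coho}(iii).

So the Levi factor is $\GL_1^k\times\OO(V_k)$ with $k\in\{1,2\}$. A nontrivial character in $\psi'$ is self-dual and occurs only once in $\psi$. Therefore every cuspidal exponent of $\pi$ has the form $(|\cdot|^{e_1},\dots,|\cdot|^{e_k})$, with $e_i\in\{s_1,\dots,-s_1\}$.

Take $p$ as in Lemma \ref{prime} and apply the geometric lemma. The only piece of the Jacquet module with exponents of this form comes from the trivial representation of $\OO(W)$. It exists only if $a+1\ge2k$, and this gives $t_k>0$. On this piece, $(\Q_p^\times)^k$ acts by the character $(|\cdot|^{-s_1},\dots,|\cdot|^{-s_k})$. So this is the only cuspidal exponent of $\pi$, and it occurs without logarithmic terms.

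This proves the lemma for $k=1$. For $k=2$, we have $(-s_1,-s_2)=(-t_2-\frac12,-t_2+\frac12)$. As a form on $\GL_2$, a constant term along $P_2$ thus has no cuspidal component and has only the exponent of $|\det|^{-t_2}$. It is therefore a multiple of that character.
\end{proof}

\subsection{The inner product with the residue}

\begin{proof}[Proof of Proposition \ref{theta} for non-cuspidal $\pi$]
Take $k$ as in Lemma \ref{constant}. Choose $\varphi\in\pi$ and an irreducible $\sigma\subset\mathcal C$ such that the constant term $\varphi_{P_k}$ has nonzero projection to $I_k(-t_k,\sigma)$. Then $(k,\sigma)$ is a support of $\pi$. Let $\langle F_s,\varphi_{P_k}\rangle$ be the pairing given by integration over $[\OO(V_k)]$ and a maximal compact subgroup of $\OO(V)(\A)$.

(i) \emph{We can choose $\Phi$ and $f$ so that $F_s$ is holomorphic at $t_k$ and $\langle F_{t_k},\varphi_{P_k}\rangle\ne0$.}

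The factor \eqref{unram} is finite and nonzero at $t_k$. At a place in $S$, smooth sections with compact support in the open orbit give entire integrals, which pair non-trivially with any prescribed nonzero vector. At the real place we must replace such a section by one that is finite under a maximal compact subgroup. This can be done by density, provided that the integral converges absolutely near $t_k$ for the spherical section.

For $k=2$, the group of integration is compact. For $k=1$, let $x\ge0$ be the coordinate on the split torus of $\OO(n-1,1)$. The section is $O(e^{-(\mathrm{Re}\,s+n/2)x})$, and the measure is $O(e^{(n-2)x})$. By Lemma \ref{support}(ii), the matrix coefficients of $\sigma_\infty$ are $O(e^{(s_1+1-n/2)x})$. So the integral converges for $\mathrm{Re}\,s>s_1-1=t_1-1$.

(ii) \emph{For this choice, $\langle\mathcal R,\varphi\rangle\ne0$.}

Let $\Lambda^T$ be Arthur's truncation operator, and put $J(s,T)=\langle\Lambda^TE(\cdot,F_s),\varphi\rangle$. For generic $s$, the formula for truncated inner products \cite{La} writes $J(s,T)$ as a sum over the standard parabolic subgroups $Q$. The term for $Q$ is the regularized integral of $E_Q\overline{\varphi_Q}$ over the cone defined by $T$. It is a combination of exponentials in $T$ with coefficients meromorphic in $s$, and the exponents are the central exponents of $E_Q\overline{\varphi_Q}$. The term $Q=\OO(V)$ is an invariant pairing. It vanishes because the infinitesimal characters differ for generic $s$.

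We determine which exponents vanish at $s=t_k$. For $k=1$, only $P_1$ contributes, with exponents $\pm s-t_1$. For $k=2$, the exponent of $\varphi$ along $B$ is $(-s_1,-s_2)$, and those of $E$ are
\[
(s-\tfrac12,\,s+\tfrac12),\quad(s-\tfrac12,\,-s-\tfrac12),\quad(-s-\tfrac12,\,s-\tfrac12),\quad(-s-\tfrac12,\,-s+\tfrac12).
\]
At $s=t_2$, an exponent of the product has first coordinate $-1$ or $-2s_1$. So no exponent along $B$ or $P_1$ vanishes. Along $P_2$, the exponents are the sums of the coordinates, namely $2(s-t_2)$, $-1-2t_2$ and $-2(s+t_2)$.

In both cases exactly one exponent vanishes at $t_k$. It comes from the summand $F_s$ of $E_{P_k}$, which contributes
\[
c\,\frac{e^{(s-t_k)l(T)}}{s-t_k}\,\langle F_s,\varphi_{P_k}\rangle,
\]
with $c\ne0$ and $l$ linear. Taking residues, $\langle\Lambda^T\mathcal R,\varphi\rangle$ is an exponential polynomial in $T$ whose purely polynomial part is the constant $c\langle F_{t_k},\varphi_{P_k}\rangle$. By Lemma \ref{residue}, $\mathcal R$ is square-integrable, so this function tends to $\langle\mathcal R,\varphi\rangle$ as $T\to\infty$. Hence $\langle\mathcal R,\varphi\rangle=c\langle F_{t_k},\varphi_{P_k}\rangle\neq0$. Since $\mathcal R\in\Theta$, the proposition follows.
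\end{proof}

\section{Vanishing theta lifts}

We prove Theorem \ref{exotic}. Assume $r>a$, and let $b\in\{r,r-1\}$ be such that $a+b$ is odd. Then $b\ge a+1$.

\subsection{The parameter}
Choose an imaginary quadratic field $M$ that is split at every prime where $G$ is not quasi-split. Let $\eta_M$ be its quadratic character, and let $v,v'$ be two inert primes. For $d\ge1$, there is a unitary Hecke character of $M$ with infinity type $(z/|z|)^d$ and restriction $\eta_M^d$ to $\A^\times$. Twist it by an anticyclotomic character of finite order that is highly ramified at $v$ and $v'$. Its automorphic induction is then a self-dual cuspidal representation of $\GL_2(\A)$ with weights $\pm\frac d2$. This representation is symplectic for odd $d$ and orthogonal for even $d$. It is supercuspidal at $v$ and $v'$, a principal series at the split primes, and nowhere a twist of the Steinberg representation.

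Let $\tau$ be such a representation with $d=a+b$, and let $\tau'$ be one with $d=n$. Twisting $\tau$ by an odd quadratic character that is trivial at the primes dividing its conductor changes its root number. So we may assume that the root number is $-1$, and hence
\begin{equation}\label{zero}
L(\tfrac12,\tau)=0.
\end{equation}
Put
\[
\psi=R_a\boxplus\psi',\qquad \psi'=(\tau\boxtimes R_b)\boxplus\tau'\boxplus\eta .
\]
Here $\tau'$ is included only if $b=r-1$. The character $\eta$ is included only if $n$ is even, and it is chosen so that $\det\psi=\eta_V$. Then $\psi$ is a discrete parameter for $G^*$, and it satisfies \eqref{inf}.

The only block with $b_i=a$ is $R_a$; give it the index $0$. By Proposition \ref{galois}, $\GQ$ acts unipotently on $\PH^{2r}[\psi]^K(r)$. All Hodge--Tate weights are $0$, so the inertia group at $\ell$ has finite image \cite{Sen}. But every nonzero continuous additive character $\GQ\to\bar\Q_\ell$ is infinitely ramified at $\ell$. The action is therefore trivial. It remains to show that $\PH^{2r}[\psi]\not\subset\SC^r$.

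\subsection{Existence of the classes}
Let $\pi_p$ be an irreducible representation of $G(\Q_p)$. Consider the characters of $\GL_1$ in its cuspidal support, and their real exponents $e$. Let $\mathcal X(\pi_p)$ be the multiset of those $|e|$ that are nonzero and lie in $s_0+\Z$. It is unchanged by the twists $\chi\circ\nu$ and by the outer automorphism, so it is also defined for representations of $\OO(V)(\Q_p)$.

\begin{lemma}\label{existence}
Some irreducible representation $\pi_f$ of $G(\A_f)$ occurs in $\PH^{2r}[\psi]$ and has the following properties.
\begin{itemize}
\item[(i)] For every $p$, the elements of $\mathcal X(\pi_p)$ are distinct and at most $s_1$.
\item[(ii)] If $n$ is even and $\eta=1$, then $1\notin\mathcal X(\pi_{v'})$.
\end{itemize}
\end{lemma}
\begin{proof}
For even $n$ we follow \cite{Ar}: test functions are invariant under the outer automorphism, and representations are taken up to it. Let $\mathcal D_p(f_p)=f_p^{G^*}(\psi_p)$ be the transfer to $G(\Q_p)$ of Arthur's stable character. We claim that $\mathcal D_p$ is a nonzero virtual character, all of whose constituents satisfy (i).

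Suppose that $G$ is quasi-split at $p$. The parameter $\psi_p$ is trivial on the Weil--Deligne $\SL_2$. Let $\hat\psi_p$ be the tempered parameter obtained by exchanging the two copies of $\SL_2$. Up to sign, $\mathcal D_p$ is the Aubert dual of the stable character of the $L$-packet $\Pi(\hat\psi_p)$; see \cite[\S7.1]{Ar} and \cite{AGIKMS}. Aubert duality preserves cuspidal supports. For a member of this packet, the general linear part of the cuspidal support, together with its dual, is contained in the infinitesimal parameter of $\hat\psi_p$ (M\oe glin; see \cite{Xu}). In that parameter, the block $\tau\boxtimes R_b$ has exponents in $s_0+\frac12+\Z$, and $\tau'$ and $\eta$ have exponent $0$. The block $R_a$ gives each of $s_1,\dots,-s_1$ once. This proves the claim at $p$.

If $G$ is not quasi-split at $p$, then $p$ splits in $M$. So $\psi_p$ comes from the parameter of a unitary character of the Levi subgroup $\GL_b\times\GL_1^{r-b}\times\SO(W)$, where $\dim W=a+1$. This Levi subgroup exists over $\Q_p$, since $V$ has anisotropic kernel of dimension at most $a+1$ there. Transfer commutes with parabolic induction, and it matches the trivial characters of inner forms up to sign. So $\mathcal D_p$ is a nonzero multiple of the induced character, and the same count of exponents gives (i).

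The parameters $\hat\psi_v$ and $\hat\psi_{v'}$ are discrete. Let $f_v$ be the sum of pseudo-coefficients of the members of $\Pi(\hat\psi_v)$. This packet is in bijection with the characters of its component group. The endoscopic character identities \cite[Thm.~2.2.1]{Ar} and orthogonality of characters then show that $f_v$ has zero transfer to every $H\ne G^*$. Since $f_v$ has trace zero on properly induced representations, $\mathcal D_v(f_v)=\pm|\Pi(\hat\psi_v)|\ne0$. An irreducible $\pi_v$ with $\tr\pi_v(f_v)\neq0$ has the cuspidal support of a member of the packet, as one sees by expanding it in standard modules. So it satisfies (i).

For $f=f_v\otimes\bigotimes_{p\ne v}f_p$, only $H=G^*$ survives in \eqref{mu}. Proposition \ref{galois} and the stable multiplicity formula \cite[Thm.~4.1.2]{Ar} give
\[
\tr(f\mid\PH^{2r}[\psi])=m_0(f)=c\,f_\infty^{G^*}(\psi_\infty)\,\mathcal D_v(f_v)\prod_{p\ne v}\mathcal D_p(f_p),\qquad c\ne0 .
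\]
The packet of $\psi_\infty$ is an Adams--Johnson packet \cite{AMR}. Its members contribute nonzero terms of the same sign to $f^{G^*}_\infty(\psi_\infty)$ \cite[\S9]{Ko}, so this factor is nonzero.

For each $p\ne v$, prescribe a constituent $\pi_p$ of $\mathcal D_p$, unramified for almost all $p$. By linear independence of characters, there is $\pi_v$ with $\tr\pi_v(f_v)\ne0$ such that $\pi_f=\bigotimes\pi_p$ occurs in $\PH^{2r}[\psi]$. It satisfies (i).

In the situation of (ii), $\hat\psi_{v'}$ contains $R_1$, $R_a$ and at least one more summand. So the packet has a member whose character takes opposite signs on $R_1$ and $R_a$. The supercuspidal part of its support retains the Jordan blocks $R_1$ and $R_3$ \cite{Xu}. Hence $|\cdot|^{\pm1}$ does not occur in the general linear part. Prescribe $\pi_{v'}$ to be the Aubert dual of this member.
\end{proof}

\subsection{The classes are not special}
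We use two results of Yamana \cite{Ya} on the complete $L$-function of a cuspidal representation $\sigma$ of $\OO(V_k)(\A)$. The second is a form of the Rallis inner product formula; see also \cite[\S1]{GQT}.
\begin{itemize}
\item[(Y1)] Each local factor is the product of the factor of the tempered Langlands datum and the factors of the general linear data and their duals. Tempered factors are holomorphic for $\mathrm{Re}\,s>0$.
\item[(Y2)] Suppose that the first nonzero theta lift of $\sigma$ is to $\Mp_{2r}$. If $s_k\ge1$, then $L(s,\sigma)$ has a pole at $s_k$. If $s_k=\frac12$, then it does not vanish at $s_k$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{exotic}]
Take $\pi_f$ as in Lemma \ref{existence}, and suppose that $\PH^{2r}[\psi]\subset\SC^r$. By Proposition \ref{special}, some twist $\pi_f\otimes(\chi\circ\nu)$ occurs in the finite part of a lift $\Pi=\Theta_V(\Sigma)$ of type $r$. The parameter of $\Pi$ is $\psi\otimes\chi$, and $\mathcal X(\Pi_p)=\mathcal X(\pi_p)$.

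Let $k$ be maximal with $\sigma=\Theta_{V_k}(\Sigma)\ne0$. By (T1)--(T3), $(k,\sigma)$ is a support of $\Pi$. The lift of $\sigma$ to $\Mp_{2r}$ is nonzero by adjunction, and it is the first nonzero lift by Lemma \ref{support}. Formula \eqref{Lsigma} holds with $\psi\otimes\chi$ in place of $\psi$.

If $k\ge1$, then $|\cdot|^{s_1}$ is an isobaric constituent of $\psi\otimes\chi$, so $\chi=1$. Suppose that $s_k\in\{0,1\}$. Then $n$ is even, $k\ge1$ and $1\in\mathcal X(\Pi_{v'})$, so $\eta\ne1$ by Lemma \ref{existence}(ii). But $s_k=0$ would make the trivial character occur twice in $\psi$. Therefore $s_k\ge\frac12$, and $\eta\ne1$ if $s_k=1$.

\emph{Every local factor of $L(s,\sigma)$ is holomorphic at $s_k$.} At the real place, this follows from (Y1) and Lemma \ref{support}(ii). At a prime $p$, a pole would require a character of exponent $\pm s_k$ in the cuspidal support of $\sigma_p$, by (Y1). For $k=0$, the multiset $\mathcal X(\Pi_p)$ would then contain $s_0$. For $k\ge1$, it would contain $s_k$ twice. Both contradict Lemma \ref{existence}(i).

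So the conclusion of (Y2) holds for the partial $L$-function $L^S(s,\sigma)$. If $\chi\ne1$, then $k=0$, and $L^S(s,\psi\otimes\chi)$ is holomorphic at $s_0>1$. This is a contradiction. If $\chi=1$, then
\[
L^S(s,\sigma)=L^S(s,R_{a-2k})\,L^S(s,\psi').
\]
The first factor has a simple pole at $s_k$ if $s_k\ge1$, and it equals $1$ if $s_k=\frac12$. The second is a product of $L$-functions that are holomorphic at $s_k$. One of them is $L^S(s+\frac12-s_k,\tau)$, because $s_k-\frac12=\frac a2-k$ lies between $0$ and $\frac{b-1}2$ and is congruent to $\frac{b-1}2$ modulo $\Z$. It vanishes at $s_k$ by \eqref{zero}.

Thus $L^S(s,\sigma)$ has no pole at $s_k$ if $s_k\ge1$, and it vanishes there if $s_k=\frac12$. This contradicts (Y2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMR} N.~Arancibia, C.~M\oe glin and D.~Renard, Paquets d'Arthur des groupes classiques et unitaires, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

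\bibitem{Ar} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem{AGIKMS} H.~Atobe, W.~T. Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W. Shin, Local intertwining relations and co-tempered $A$-packets of classical groups, arXiv:2410.13504.

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

\bibitem{Be} A.~Beilinson, $p$-adic periods and derived de Rham cohomology, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{BLMM} N.~Bergeron, Z.~Li, J.~Millson and C.~M\oe glin, The Noether--Lefschetz conjecture and generalizations, \emph{Invent. Math.} 208 (2017); section numbers refer to arXiv:1412.3774.

\bibitem{BMM} N.~Bergeron, J.~Millson and C.~M\oe glin, Hodge type theorems for arithmetic manifolds associated to orthogonal groups, \emph{Int. Math. Res. Not.} (2017).

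\bibitem{BR} D.~Blasius and J.~Rogawski, Tate classes and arithmetic quotients of the two-ball, in \emph{The zeta functions of Picard modular surfaces}, Montr\'eal, 1992.

\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem{GQT} W.~T. Gan, Y.~Qiu and S.~Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).

\bibitem{GT} W.~T. Gan and S.~Takeda, A proof of the Howe duality conjecture, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{GJS} D.~Ginzburg, D.~Jiang and D.~Soudry, Poles of $L$-functions and theta liftings for orthogonal groups, \emph{J. Inst. Math. Jussieu} 8 (2009).

\bibitem{HD} C.~Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

\bibitem{HLR} G.~Harder, R.~P. Langlands and M.~Rapoport, Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen, \emph{J. Reine Angew. Math.} 366 (1986).

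\bibitem{HZ} M.~Harris and S.~Zucker, Boundary cohomology of Shimura varieties III, \emph{M\'em. Soc. Math. Fr.} 85 (2001).

\bibitem{HH} H.~He and J.~W. Hoffman, Picard groups of Siegel modular 3-folds and $\theta$-liftings, \emph{J. Lie Theory} 22 (2012).

\bibitem{Ho} R.~Howe, Transcending classical invariant theory, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{JS0} H.~Jacquet and J.~Shalika, A non-vanishing theorem for zeta functions of $\GL_n$, \emph{Invent. Math.} 38 (1976).

\bibitem{JS} H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic representations I, II, \emph{Amer. J. Math.} 103 (1981).

\bibitem{JiS} D.~Jiang and D.~Soudry, On the genericity of cuspidal automorphic forms of $\SO(2n+1)$, II, \emph{Compos. Math.} 143 (2007).

\bibitem{Ko} R.~Kottwitz, Shimura varieties and $\lambda$-adic representations, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press, 1990.

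\bibitem{Ku} S.~Kudla, Algebraic cycles on Shimura varieties of orthogonal type, \emph{Duke Math. J.} 86 (1997).

\bibitem{KM} S.~Kudla and J.~Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, \emph{Publ. Math. IH\'ES} 71 (1990).

\bibitem{KR} S.~Kudla and S.~Rallis, Poles of Eisenstein series and $L$-functions, in \emph{Festschrift in honor of I.~I. Piatetski-Shapiro II}, Weizmann, 1990.

\bibitem{La} E.~Lapid, On Arthur's asymptotic inner product formula of truncated Eisenstein series, in \emph{On certain $L$-functions}, Clay Math. Proc. 13, 2011.

\bibitem{Mo} C.~M\oe glin, Non nullit\'e de certains rel\`evements par s\'eries th\'eta, \emph{J. Lie Theory} 7 (1997).

\bibitem{Mos} A.~Mostaed, Automorphic cohomology and the limits of algebraic cycles, arXiv:2602.06865.

\bibitem{PT} S.~Patrikis and R.~Taylor, Automorphy and irreducibility of some $l$-adic representations, \emph{Compos. Math.} 151 (2015).

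\bibitem{Pe} Z.~Peng, Multiplicity formula and stable trace formula, \emph{Amer. J. Math.} 141 (2019).

\bibitem{Pr} T.~Przebinda, The duality correspondence of infinitesimal characters, \emph{Colloq. Math.} 70 (1996).

\bibitem{Qiu} Y.~Qiu, Tate classes on Siegel 3-folds, arXiv:2105.03916.

\bibitem{Ral} S.~Rallis, On the Howe duality conjecture, \emph{Compos. Math.} 51 (1984).

\bibitem{Ram} D.~Ramakrishnan, Problems arising from the Tate and Beilinson conjectures in the context of Shimura varieties, in \emph{Automorphic forms, Shimura varieties, and $L$-functions II}, Academic Press, 1990.

\bibitem{Sen} S.~Sen, Lie algebras of Galois groups arising from Hodge--Tate modules, \emph{Ann. of Math.} 97 (1973).

\bibitem{Sh} S.~W. Shin, Weak transfer from classical groups to general linear groups, \emph{Essent. Number Theory} 3 (2024).

\bibitem{VZ} D.~Vogan and G.~Zuckerman, Unitary representations with nonzero cohomology, \emph{Compos. Math.} 53 (1984).

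\bibitem{Xu} B.~Xu, On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$, \emph{Manuscripta Math.} 154 (2017).

\bibitem{Ya} S.~Yamana, $L$-functions and theta correspondences, \emph{Invent. Math.} 196 (2014).

\bibitem{Za} Yu.~G. Zarhin, Hodge groups of K3 surfaces, \emph{J. Reine Angew. Math.} 341 (1983).

\bibitem{Zhu} Y.~Zhu, The stabilization of the Frobenius--Hecke traces on the intersection cohomology of orthogonal Shimura varieties, \emph{Ast\'erisque} 453 (2024); arXiv:1801.09404.

\end{thebibliography}
\end{document}
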